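\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\M}{\mathfrak M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{Monochromatic Pythagorean quadruples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chow, Lindqvist, and Prendiville proved that every finite coloring of the positive integers admits a monochromatic solution of $x_1^2+x_2^2+x_3^2+x_4^2=x_5^2$. We remove one variable, proving the same for $x^2+y^2+z^2=w^2$. Adapting Griesmer's method for sumsets with a sparse summand, we identify the limiting count of solutions with a convolution on a compact group. This also gives a Roth theorem in the squares for certain equations in four variables.
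\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Colorings and sums of squares}

Schur proved that whenever the positive integers are colored with finitely many colors, some color class contains a solution of $x+y=z$. Erd\H{o}s and Graham \cite{EG} asked whether this remains true when each variable is replaced by its square. Their question is open, and one measure of progress is the number of squares which must be allowed on the left-hand side.

\begin{notation}
We write $\N=\{1,2,\dots\}$, $[N]=\{1,\dots,N\}$, $\T=\R/\Z$, and $e(t)=e^{2\pi it}$. The average over a finite set $I$ is denoted $\E_{n\in I}$. The letter $p$ always denotes a prime, and $\Zh=\prod_p\Z_p$.
\end{notation}

\begin{definition}
The \textit{upper density} of $A\subset\N$ is
$$\bar d(A):=\limsup_{N\to\infty}\frac{|A\cap[N]|}{N}.$$
We use two further terms.
\begin{enumerate}
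\item[$\bullet$] An equation is \textit{partition regular} if, for every finite coloring of $\N$, it has a solution consisting of distinct integers of one color.
\item[$\bullet$] A set $B\subset\N$ is \textit{multiplicatively syndetic} if there is an $M$ such that $B$ meets $\{n,2n,\dots,Mn\}$ for every $n\in\N$.
\end{enumerate}
A set $B$ of the latter kind has $\bar d(B)\geq M^{-2}$.
\end{definition}

\begin{theorem}[\cite{CLP}]\label{five}
The equation $x_1^2+x_2^2+x_3^2+x_4^2=x_5^2$ is partition regular.
\end{theorem}

With fewer variables, the results known to us restrict the coloring or weaken the conclusion. Colorings with two colors were treated by computer, in \cite{HKM} for three variables and in \cite{MP} for four. Following Frantzikinakis and Host \cite{FH}, Frantzikinakis, Klurman, and Moreira \cite{FKM} showed that any two of the three variables in $x^2+y^2=z^2$ can be given the same color. Colorings defined by multiplicative functions are treated in \cite{FKM} and \cite{AM}. Our main theorem settles the case of four variables.

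\begin{theorem}\label{main}
The equation $x^2+y^2+z^2=w^2$ is partition regular.
\end{theorem}

\begin{remark}
Theorem \ref{five} is proved by the circle method, and there is a basic obstacle to using that method in four variables. Our equation has on the order of $N^2$ solutions in $[N]^4$. For every $f:[N]\to\{-1,1\}$, however random, we have $\int_0^1|\sum_nf(n)e(n^2\theta)|^4\,d\theta\geq N^2$. So the usual bound for the error term is never smaller than the main term.
\end{remark}

\subsection{Dense sets}

Browning and Prendiville \cite{BP} proved an analogue of Roth's theorem for diagonal quadratic equations whose coefficients sum to $0$, again in at least five variables. Our method gives such a theorem for a family of equations in four variables, the simplest being $x^2+4y^2+4z^2=9w^2$.

\begin{theorem}\label{roth}
Let $c_1,c_2,c_3,c_4\in\N$ satisfy $c_1^2+c_2^2+c_3^2=c_4^2$. If $\bar d(A)>0$, then there are distinct $x,y,z,w\in A$ such that
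$$c_1^2x^2+c_2^2y^2+c_3^2z^2=c_4^2w^2.$$
\end{theorem}

\begin{remark}
The plan of the proofs comes from Griesmer's work \cite{Gri} on sumsets with a sparse summand. There the sparse set is replaced by measures dominated by an equidistributed sequence, so that their weak limits have bounded density on a compact group. The part of the problem invisible to that group is shown to vanish. What remains is a convolution, and the Steinhaus lemma gives an open set on which it is positive.

We carry out this plan with every summand sparse, namely with dense subsets of the squares. The first and last steps survive. The vanishing step, which in \cite{Gri} follows from the ergodic theorem, needs a new argument.
\end{remark}

\begin{remark}
That argument is a variant of K\'atai's orthogonality criterion \cite{Kat}. The idea of combining this criterion with Gowers norms and nilsequences to study quadratic equations is due to Frantzikinakis and Host \cite{FH}. Our variant moves divisors of nearly equal size between $w+z$ and $w-z$. That such divisors are plentiful is a phenomenon familiar from Maier and Tenenbaum \cite{MT}, although we need only a short counting argument. The reduction to multiplicatively syndetic sets comes from \cite{CLP} and \cite{Cha}. The deepest results we quote are Matthiesen's theorem on correlations of sums of two squares and the Green--Tao theory of nilsequences.
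\end{remark}

\subsection{Outline of the article}

Theorem \ref{main} follows from Theorem \ref{refined}, in which $z$ and $w$ are taken from an arbitrary dense set. Theorems \ref{refined} and \ref{roth} both follow from Proposition \ref{formula}, a limit formula for the number of solutions.

Section \ref{prelim} collects our tools. In Section \ref{proofs} we first derive the theorems from the formula and then prove the formula. Section \ref{examples} contains two examples, and Section \ref{questions} lists some problems left open.

\section{Preliminaries from higher order Fourier analysis}\label{prelim}

\subsection{A parametrization}

For $v=(v_1,v_2)\in\Z[i]^2$ define $x,y,z,w$ by
\begin{align}\label{param}
x+iy=v_1v_2,\qquad z=\frac{|v_1|^2-|v_2|^2}{2},\qquad w=\frac{|v_1|^2+|v_2|^2}{2}.
\end{align}
Then $x^2+y^2+z^2=w^2$. Functions on $[N]$ will always be extended by $0$ to $\Q$. For four such functions let
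$$\Lambda_N(f_1,f_2,f_3,f_4):=\frac1{N^2}\sum_{v\in\Z[i]^2}f_1(x)f_2(y)f_3(z)f_4(w).$$

\begin{lemma}\label{basic}
The form $\Lambda_N$ is invariant under cyclic permutations of $f_1,f_2,f_3$. Moreover, for each $j$,
\begin{align}\label{L2}
|\Lambda_N(f_1,\dots,f_4)|\ll\bigl(\E_{n\in[N]}|f_j(n)|^2\bigr)^{1/2}\prod_{i\neq j}\|f_i\|_\infty.
\end{align}
\end{lemma}

\textit{Proof.} We have $w\in\Z$ exactly when $v_1\equiv v_2\pmod{1+i}$. The injective map
$$(v_1,v_2)\mapsto\frac1{1+i}(v_1+\bar v_2,\ v_2-\bar v_1)$$
sends such $v$ into $\Z[i]^2$ and changes $(x,y,z,w)$ to $(y,z,x,w)$. It therefore permutes each of the finite sets on which $w$ is a given integer. This proves the symmetry.

It now suffices to prove (\ref{L2}) for $j=3,4$. Among the $v,v'$ with $w(v),w(v')\leq N$, the number of pairs with $z(v)=z(v')$, or with $w(v)=w(v')$, is at most
$$2\int_0^1\Bigl|\sum_{|m|\leq\sqrt{2N}}e(m^2\theta)\Bigr|^8d\theta\ll N^3,$$
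by Jacobi's four square theorem. Apply the Cauchy--Schwarz inequality. \hfill $\square$

\subsection{Limit functions}

Fix a sequence of integers $N\to\infty$ and a nonprincipal ultrafilter on its index set. We write $\lim$ for limits along this ultrafilter and suppress the index. Moduli, nilmanifolds, and constants are independent of $N$. Frequencies and polynomial sequences may depend on $N$.

A \textit{limit function} is a uniformly bounded sequence of functions $f:[N]\to\mathbb C$. We put $\langle f,f'\rangle=\lim\E_{n\in[N]}f(n)\overline{f'(n)}$ and $\Lambda=\lim\Lambda_N$. Modulo null functions, the limit functions are exactly the bounded elements of $L^2$ of a probability space, the Loeb space of $[N]$. The orthogonal projection onto the closure of a unital, conjugation invariant algebra of limit functions is a conditional expectation. In particular it sends limit functions to limit functions.

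Let $\T^*$ be the ultrapower of $\T$. For $j=1,2$ let
$$\M_j:=\{\alpha\in\T^*:\lim N^j\|q\alpha\|<\infty\text{ for some }q\in\N\},$$
where $\|\cdot\|$ is the distance to $0$. These groups are divisible, and the quotients $\T^*/\M_j$ are vector spaces over $\Q$. Put $\mathcal V=\T^*/\M_1$, and fix a decomposition $\T^*=\M_2\oplus\Theta$. We use Weyl's inequality in the following form.

\medskip
\noindent (W): If $I$ is an interval with $|I|\gg N$ and $\lim|\E_{n\in I}e(\alpha n^2+\beta n)|>0$, then $\alpha\in\M_2$. If moreover $\alpha=0$, then $\beta\in\M_1$.
\medskip

A \textit{cutoff} is the indicator function of a set $\{n:n/N\in J,\ n\equiv a\pmod q\}$, where $J\subset[0,1]$ is a fixed interval. When $\alpha\in\M_2$ and $\beta\in\M_1$, the function $e(\alpha n^2+\beta n)$ is a uniform limit of linear combinations of cutoffs.

\subsection{Nilsequences}

We follow the conventions of \cite{GT3}. Let $G$ be a connected, simply connected Lie group with a lattice $\Gamma$ and a rational filtration $G=G_1\supset G_2\supset G_3=\{1\}$, so that $G_2$ is central and contains $[G,G]$. A \textit{nilsequence} is a function $F(g(n)\Gamma)$, where $F$ is a fixed Lipschitz function on $G/\Gamma$ and $g$ is a polynomial sequence for this filtration.

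A \textit{horizontal character} is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subset\Z$. If $\eta$ vanishes on $G_2$, then $\eta\circ g$ is affine, and we write $\theta_\eta\in\mathcal V$ for the class of its slope. We say that $F$ has \textit{vertical frequency} $\xi$ if $\xi:G_2\to\R$ is a continuous homomorphism, integral on $G_2\cap\Gamma$, such that $F(\gamma u)=e(\xi(\gamma))F(u)$ for all $\gamma\in G_2$ and $u\in G/\Gamma$.

We quote three theorems, stated for limits along our ultrafilter.
\begin{enumerate}
\item[(N1)] (The inverse theorem; \cite{GT1}, and \cite{GTZ}, Theorem 1.3.) A limit function $f$ orthogonal to every nilsequence satisfies $\lim\|f\|_{U^3[N]}=0$.
\item[(N2)] (\cite{GT3}, Theorem 2.9.) Suppose $G_2=[G,G]$, $\int F=0$, and $\eps>0$. There is a finite set of nontrivial horizontal characters, depending only on $G/\Gamma$, $F$, and $\eps$, with the following property. If $I$ is an interval with $|I|\gg N$ and $\lim|\E_{n\in I}F(g(n)\Gamma)|>\eps$, then $\theta_\eta=0$ for some $\eta$ in this set.
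\item[(N3)] (Factorization; \cite{GT3}, Sections 9 and 10.) Suppose $\theta_\eta=0$ for some nontrivial $\eta$ vanishing on $G_2$. Then $F(g(n)\Gamma)$ is a uniform limit on $[N]$ of linear combinations of products of a cutoff and a nilsequence from a nilmanifold of smaller dimension.
\end{enumerate}

Call a nilsequence \textit{basic} if $|F|\leq1$, $F$ has a vertical frequency $\xi$, and $\theta_\eta\neq0$ for every nontrivial $\eta$ vanishing on $G_2$. Call it \textit{nonabelian} if in addition $\xi$ is nontrivial on $[G,G]$. We regard a quadratic phase $e(\alpha n^2+\beta n)$ as a basic nilsequence with $G=G_2=\R$.

\begin{lemma}\label{nil}
Let $\phi_1,\dots,\phi_r$ be basic nilsequences, at least one of them nonabelian, and let $\eps>0$. There is a finite set $\Xi\subset\mathcal V^r\setminus\{0\}$ with the following property. If $d_1,\dots,d_r$ are fixed integers and $\sum_id_i\theta_i\neq0$ for all $\theta\in\Xi$, then
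$$\lim\Bigl|\E_{n\in I}\prod_i\phi_i(n_i+d_in)\Bigr|\leq\eps$$
for all integers $n_i$ and intervals $I$, possibly depending on $N$, with $|I|\gg N$. If $\phi_i$ is a quadratic phase, then $\theta_i=0$ for all $\theta\in\Xi$.
\end{lemma}

\textit{Proof.} The product is a nilsequence on the product nilmanifold $G/\Gamma$. Its vertical frequency $\xi$ is nontrivial on $[G,G]$, so the function defining it has mean $0$. This function descends to the nilmanifold belonging to $\bar G=G/\ker\xi$, where $\bar G_2=[\bar G,\bar G]\cong\R$.

A horizontal character of $\bar G$ is a tuple $(\eta_1,\dots,\eta_r)$ of horizontal characters of the factors, each vanishing on the second term of the filtration. Along our sequence its slope is $\sum_id_i\theta_{\eta_i}$. Let $\Xi$ consist of the tuples $(\theta_{\eta_i})_i$ arising from the finite set in (N2). They are nonzero because the $\phi_i$ are basic. \hfill $\square$

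\medskip

An \textit{elementary function} is the product of a cutoff with one of the following.
\begin{enumerate}
\item[I.] A phase $e(\alpha n^2)$ with $\alpha\in\Theta$.
\item[II.] A phase $e(\alpha n^2+\beta n)$ with $\alpha\in\Theta$ and $\beta\notin\M_1$.
\item[III.] A nonabelian basic nilsequence.
\end{enumerate}
Let $\mathcal K$ be the closed span of the functions of type I. It will play the role of the Kronecker factor. Let $\mathcal Z\supset\mathcal K$ be the closed span of all products of a cutoff and a nilsequence. Both spaces are closures of algebras.

\begin{lemma}\label{span}
The orthogonal complement of $\mathcal K$ in $\mathcal Z$ is the closed span of the elementary functions of types \textup{II} and \textup{III}.
\end{lemma}

\textit{Proof.} Type II is orthogonal to type I by (W). Type III is orthogonal to type I by Lemma \ref{nil}, with $r=2$ and with $d_1=d_2$ a common modulus of the cutoffs.

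It remains to show that elementary functions span $\mathcal Z$. By (N3) and induction on dimension, we need only consider nilsequences with $\theta_\eta\neq0$ for all nontrivial $\eta$ vanishing on $G_2$. By Fej\'er's theorem on the torus $G_2/(G_2\cap\Gamma)$, we may assume that $F$ has a vertical frequency. If this frequency is nontrivial on $[G,G]$, we have a multiple of a function of type III. Otherwise $F$ is a function on the torus $G/[G,G]\Gamma$, and the nilsequence is a uniform limit of linear combinations of quadratic phases. After absorbing frequencies from $\M_2$ and $\M_1$ into cutoffs, these have type I or II. \hfill $\square$

\subsection{Sums of two squares}

Let $r(n)$ be the number of $u\in\Z[i]$ with $|u|^2=n$. We write $|a+ib|^2=a^2+b^2$ over any ring. Let $\rho_p$ be the density of the image of Haar measure on $\Z_p[i]$ under $u\mapsto|u|^2$. Then $\int\rho_p=1$ and $\rho_p\leq2(1+\ord_p)$, and for odd $p$ we have $|\rho_p-1|\leq1/p$ on the units.

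\begin{theorem}[\cite{Mat}, Theorem 1.1]\label{matt}
Let $L_1,\dots,L_m:\Z^d\to\Z$ be fixed nonconstant affine forms, no two of whose linear parts are proportional. Let $\mathcal B\subset[-CN,CN]^d$ be a convex body on which they are positive. Then
$$\sum_{n\in\mathcal B\cap\Z^d}\prod_{j=1}^mr(L_j(n))=\pi^m\operatorname{vol}(\mathcal B)\prod_p\beta_p+o(N^d),$$
where $\beta_p=\int_{\Z_p^d}\prod_j\rho_p(L_j)$.
\end{theorem}

Here $\beta_p=1+O(p^{-2})$. To see this, expand the product in the functions $\rho_p(L_j)-1$. For large $p$, the terms with one such factor integrate to $0$. The terms with at least two are $O(p^{-2})$, since the forms are pairwise independent modulo $p$.

For $Q\in\N$ we approximate $r$ by the periodic function
$$r_Q(n):=\frac\pi Q\,\bigl|\{u\in\Z[i]/Q\Z[i]:|u|^2\equiv n\pmod Q\}\bigr|.$$

\begin{lemma}\label{weights}
Let $\psi_1,\dots,\psi_4$ be pairwise independent linear forms in $(s,t)$ with nonzero rational coefficients. Let $R=[1,\sigma_1N]\times[1,\sigma_2N]$, $P\in\N$, and $\eps>0$. There is a multiple $Q$ of $P$ such that, for all functions $h_i$ bounded by $1$,
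$$\lim\frac1{N^2}\Bigl|\sum_{\substack{(s,t)\in R\\ \gcd(st,P)=1}}\bigl(r(s)r(t)-r_Q(s)r_Q(t)\bigr)\prod_{i=1}^4h_i(\psi_i(s,t))\Bigr|\leq\eps.$$
\end{lemma}

\textit{Proof.} The indicator of the condition $\gcd(st,P)=1$ is a linear combination of characters of $(\Z/P\Z)^2$. Each character is a function of $\psi_1$ times a function of $\psi_2$. We may therefore drop the condition, after decreasing $\eps$.

Let $\Delta(s,t)=1_R(s,t)(r(s)r(t)-r_Q(s)r_Q(t))$, and let $e_i\in\Z^2$ generate the kernel of $\psi_i$. Both coordinates of $e_i$ are nonzero. Applying the Cauchy--Schwarz inequality along each of $e_1,\dots,e_4$ eliminates the $h_i$. It bounds the sixteenth power of our normalized sum by a constant, independent of $Q$, times
\begin{align}\label{cube}
\frac1{N^6}\sum_{n\in\Z^2}\ \sum_{m\in\Z^4}\ \prod_{\omega\in\{0,1\}^4}\Delta\Bigl(n+\sum_i\omega_im_ie_i\Bigr).
\end{align}
The range of summation is a convex body $\mathcal B\subset\R^6$. The $32$ coordinates of the $16$ points are pairwise independent linear forms.

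Take $Q=\prod_{p\leq U}p^l$ and expand (\ref{cube}) into $2^{16}$ signed terms. Split each term into residue classes modulo $Q$ and apply Theorem \ref{matt}. The term is asymptotic to $\pi^{32}\operatorname{vol}(\mathcal B)N^{-6}$ times a product of local factors. The factors with $p>U$ have product $1+O(1/U)$. The factor at $p\leq U$ is the factor $\beta_p$ of the full system of $32$ forms, except that some copies of $\rho_p$ are replaced by their averages over classes modulo $p^l$. These averages tend to $\rho_p$ in $L^{32}$ as $l\to\infty$.

Letting $l\to\infty$ and then $U\to\infty$, we find that all the terms have the same limit. Their signs sum to $0$, so (\ref{cube}) can be made arbitrarily small. \hfill $\square$

\subsection{Limits of dominated measures}

Let $\Theta_0$ be a countable subspace of $\Theta$, and let $K=\operatorname{Hom}(\Theta_0,\T)\subset\T^{\Theta_0}$. This is a compact metrizable group, and every nonzero rational number acts on it as an automorphism preserving Haar measure. Let $\Omega=[0,1]\times\Zh$, with the product of Lebesgue and Haar measure. Choose a representing sequence for each $\alpha\in\Theta_0$, and put
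$$\iota(n)=\bigl(n/N,\ n,\ (n^2\alpha)_{\alpha\in\Theta_0}\bigr)\in\Omega\times\T^{\Theta_0}.$$
Functions on $\Omega$ are extended by $0$ to the adeles $\R\times(\Q\otimes\Zh)$. Multiplication by a nonzero rational number preserves the measure of this larger group.

The next lemma is our version of the domination argument in \cite{Gri}.

\begin{lemma}\label{dominate}
If $0\leq f\leq1$ is a limit function, then the measures $\frac1N\sum_nf(n)\delta_{\iota(n)}$ converge weakly to a measure on $\Omega\times K$ with a density $\Phi_f$ satisfying $0\leq\Phi_f\leq1$. If $\lambda\geq1$ is rational and $f^\lambda(n):=f(\lambda n)$, then
\begin{align}\label{dilate}
\Phi_{f^\lambda}(\omega,k)=\Phi_f(\lambda\omega,\lambda^2k)\quad\text{almost everywhere.}
\end{align}
\end{lemma}

\textit{Proof.} For $f=1$, (W) shows that the limit is the product measure on $\Omega\times K$. For general $f$ the measures are dominated by those for $f=1$, and so is their limit.

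For an integer $\lambda$, the map $(\omega,k)\mapsto(\lambda\omega,\lambda^2k)$ sends $\iota(n)$ to $\iota(\lambda n)$. It thus carries the measures belonging to $f^\lambda$ to those belonging to the restriction of $f$ to $\lambda\Z$. This gives (\ref{dilate}). If $\lambda=a/b$ in lowest terms, use the identity $(f^\lambda)^b=f^a$ and the fact that $f^\lambda$ is supported on $b\Z$. \hfill $\square$

\medskip

We extend $f\mapsto\Phi_f$ linearly to all limit functions. Say that $\Theta_0$ \textit{supports} $f$ if $f$ is orthogonal to all functions of type I with $\alpha\notin\Theta_0$. Functions of type I with different frequencies are orthogonal, so any countable family of limit functions is supported by some $\Theta_0$.

The map $f\mapsto\Phi_f$ annihilates $\mathcal K^\perp$. For a cutoff $u$ and $\alpha\in\Theta_0$, it sends $u(n)e(\alpha n^2)$ to $u(\omega)e(k(\alpha))$, where $u$ is viewed as a function on $\Omega$. It is an isometry on the closed span of these functions.

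\section{Proof of Theorems \ref{main} and \ref{roth}}\label{proofs}

\subsection{Refinement and limit formula}

The following statement is stronger than Theorem \ref{main}.

\begin{theorem}\label{refined}
Let $\bar d(A)>0$, and let $B$ be multiplicatively syndetic. Then there are distinct $x,y\in B$ and $z,w\in A$ such that $x^2+y^2+z^2=w^2$.
\end{theorem}

Let $\mathbb X=(\mathbb C\times\Zh[i])^2$, with the product of Lebesgue and Haar measure. The formulas (\ref{param}) define adeles $x,y,z,w$ for every $v\in\mathbb X$.

\begin{proposition}\label{formula}
Let $f_1,\dots,f_4$ be limit functions supported by $\Theta_0$, and put $\Phi_i=\Phi_{f_i}$. Then $\Lambda(f_1,f_2,f_3,f_4)$ equals
\begin{align}\label{limit}
\int_{\mathbb X}\int_{K^3}\Phi_1(x,k_1)\Phi_2(y,k_2)\Phi_3(z,k_3)\Phi_4(w,k_1+k_2+k_3)\,dk\,dv.
\end{align}
\end{proposition}

We prove this in Subsection \ref{postponed}. To apply it with nonnegative $f_i$, we need only show that the inner integral has positive expectation for some absolutely continuous probability measure on $\mathbb X$. We now construct such measures.

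Fix $\omega_0=(\tau,\xi)\in\Omega$. For $n\geq2$, let $J_n$ be the dyadic interval of length $2^{-n}$ containing $\tau$, and put
$$Q_n=\prod_{p\leq n}p^n,\qquad C_n=J_n\times(\xi+Q_n\Zh),\qquad \ell_n=\prod_{p\leq n}p^{\ord_p\xi}.$$
Call $n$ \textit{suitable} if $\ord_p\xi\leq n-2$ for all $p\leq n$ and the $2$-adic unit $\xi/\ell_n$ is $1$ modulo $4$.

By the Borel--Cantelli lemmas, for almost every $\xi$ the first condition holds for all large $n$, and $\ord_p\xi=1$ for infinitely many $p\equiv3\pmod4$. The residue of $\xi/\ell_n$ modulo $4$ changes as $n$ passes each such prime. So for almost every $\omega_0$ there are infinitely many suitable $n$, and $\ell_n\to\infty$.

Call a random variable \textit{well spread} if it takes values in $C_n$ and has a density of $L^2$ norm at most $8$ with respect to normalized measure on $C_n$.

\begin{lemma}\label{local}
Let $n$ be suitable, and put $\ell=\ell_n$.
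\begin{enumerate}
\item[(i)] There are a set $D=(0,\sigma)\times m\Zh\subset\Omega$, with $m\in\N$, and an absolutely continuous probability measure on $\mathbb X$ under which $\ell z$ and $\ell w$ are well spread and
$$\E\,h(\ell x)h(\ell y)\geq\Bigl(\frac1{|D|}\int_Dh\Bigr)^2-\frac2n$$
for all measurable $h:\Omega\to[0,1]$.
\item[(ii)] Suppose that $c_1,\dots,c_4\in[n]$ are the values of $x,y,z,w$ at some $v^0\in\Z[i]^2$. Then there is an absolutely continuous probability measure on $\mathbb X$ under which $\ell x/c_1$, $\ell y/c_2$, $\ell z/c_3$, and $\ell w/c_4$ are well spread.
\end{enumerate}
\end{lemma}

\textit{Proof.} We choose the components of $v$ independently at the real place and at each prime. Two observations serve for both parts.

First let $p\leq n$. The class $(\xi+p^n\Z_p)/\ell$ consists of norms of units of $\Z_p[i]$. Indeed every unit is a norm when $p$ is odd, and units which are $1$ modulo $4$ are norms when $p=2$. Let $\zeta$ be uniformly distributed on the units with norm in this class. Since the norm is a homomorphism, $\ell|\zeta|^2$ is uniform on $\xi+p^n\Z_p$.

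Next let $p>n$. Each of $x,y,z,w$ is a nondegenerate quadratic form in four variables modulo $p$. Under Haar measure, its Fourier coefficient at a character of order $p^j$ is a product of four Gauss sums and has modulus $p^{-2j}$. Hence its distribution on $\prod_{p>n}\Z_p$ has a density whose squared $L^2$ norm is at most $\prod_{p>2}(1+2p^{-3})\leq2$.

\smallskip

(i) For $p\leq n$, take $v_1=(1+i)\zeta$ and $v_2=(1+i)p^n\zeta'$, with $\zeta'$ uniform on $\Z_p[i]$ and independent of $\zeta$. Then $z$ and $w$ equal $|\zeta|^2\mp p^{2n}|\zeta'|^2$, so $\ell z$ and $\ell w$ are uniform on $\xi+p^n\Z_p$. Also $x+iy=2ip^n\zeta\zeta'$, so $x$ and $y$ are independent and uniform on $2p^n\Z_p$. We put $m=2\ell Q_n$.

At the real place, let $v_1$ have uniform argument, with $S=\ell|v_1|^2/2$ uniform on the middle half of $J_n$. Choose $v_2$ so that $\ell v_1v_2$ is uniform on the square $(0,\sigma)^2$ and independent of $v_1$. Then $\ell z$ and $\ell w$ equal $S\mp|\ell v_1v_2|^2/(4S)$. For small $\sigma$ they lie in $J_n$ and have normalized densities at most $4$.

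For $p>n$, use Haar measure conditioned on $p\nmid v_1$. The product of these measures has density at most $\prod_{p>2}(1-p^{-2})^{-1}\leq2$. It follows that $\ell z$ and $\ell w$ are well spread.

At a prime $p>n$, each of $x$ and $y$ is uniform on $\Z_p$ for every value of $v_1$. They are independent if $v_1$ is a unit, which happens with probability at least $1-2/p$. So the operator on $L^2(\Z_p)$ describing their joint distribution fixes the constants and has norm at most $2/p$ on the functions of mean $0$. At the other places, $\ell x$ and $\ell y$ are independent and uniform on the corresponding factor of $D$. The tensor product of all the local operators thus has norm at most $2/n$ on the functions of mean $0$ on $D$. This gives the inequality.

\smallskip

(ii) For $p\leq n$, take $v=(\zeta u_1,\bar\zeta u_2)$, where $u$ is uniform on a small neighborhood of $v^0$ and independent of $\zeta$. The values of $x,y,z,w$ at $v$ are $|\zeta|^2$ times their values at $u$. If the neighborhood is small enough, each of the four variables in the statement is uniform on $\xi+p^n\Z_p$. At the real place do the same, with $\zeta>0$ and $\ell\zeta^2$ uniform on the middle half of $J_n$. For $p>n$ use Haar measure. \hfill $\square$

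\medskip

We set up the proofs of Theorems \ref{refined} and \ref{roth} together. Choose the sequence of $N$ so that $|A\cap[N]|/N\to\bar d(A)$. Regard $1_A$ and $1_B$ as limit functions, and let $\Theta_0$ support $1_A^\lambda$ and $1_B^\lambda$ for all rational $\lambda\geq1$. Write $\Phi=\Phi_{1_A}$, so that $\int\Phi=\bar d(A)>0$.

By the martingale convergence theorem we can choose $\omega_0$, with infinitely many suitable $n$ and with $\ell_n\to\infty$, such that $\phi:=\Phi(\omega_0,\cdot)$ is not null and
$$\eps_n^2:=\frac1{|C_n|}\int_{C_n}\|\Phi(\omega,\cdot)-\phi\|_{L^2(K)}^2\,d\omega\to0.$$
By the Cauchy--Schwarz inequality, every well spread variable $X$ satisfies
\begin{align}\label{spread}
\E\,\|\Phi(X,\cdot)-\phi\|_{L^1(K)}\leq8\eps_n.
\end{align}

No two of the quadratic forms $x,y,z,w$ are proportional. So a fixed proportionality between two of their values holds at only $O(N^{3/2})$ points $v$ with $w\leq N$. Hence positivity of $\Lambda$ will give solutions in distinct integers.

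\medskip

\textit{Proof of Theorem \ref{refined}.} By the Steinhaus lemma, in the form that the convolution $k'\mapsto\int\phi(k)\phi(k+k')\,dk$ is continuous, there are $c>0$ and a neighborhood $O$ of $0\in K$ such that this convolution is at least $c$ on $O+O$. Write $\Psi=\Phi_{1_B}$, and put $h(\omega)=\int_O\Psi(\omega,k)\,dk$.

We claim that the average of $h$ over any set $D=(0,\sigma)\times m\Zh\subset\Omega$ is at least a constant $c'>0$ which does not depend on $D$. Let $M$ be as in the definition of multiplicative syndeticity. By (\ref{dilate}),
$$\sum_{j\leq M}\Psi(j\omega,j^2k)\geq1$$
for almost all $(\omega,k)$ whose real coordinate lies in $(0,1/M)$. Choose a neighborhood $O'$ of $0$ with $j^2O'\subset O$ for all $j\leq M$, and integrate over $(0,\sigma/M)\times m\Zh\times O'$. Each map $(\omega,k)\mapsto(j\omega,j^2k)$ preserves measure and sends this set into $D\times O$. Thus $M\int_Dh\geq|D||O'|/M$, and we may take $c'=|O'|/M^2$.

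Let $n$ be suitable, let $\ell=\ell_n$, and apply Proposition \ref{formula} to $(1_B^\ell,1_B^\ell,1_A^\ell,1_A^\ell)$. By (\ref{dilate}) and a change of variables, the inner integral in (\ref{limit}) is
$$\int_{K^3}\Psi(\ell x,k_1)\Psi(\ell y,k_2)\Phi(\ell z,k_3)\Phi(\ell w,k_1+k_2+k_3)\,dk.$$
Restricting to $k_1,k_2\in O$, we bound this below by
$$c\,h(\ell x)h(\ell y)-\|\Phi(\ell z,\cdot)-\phi\|_{L^1(K)}-\|\Phi(\ell w,\cdot)-\phi\|_{L^1(K)}.$$
Under the measure of Lemma \ref{local}(i), the expectation is at least $c(c'^2-2/n)-16\eps_n$, by (\ref{spread}). This is positive for large $n$. So $\Lambda(1_B^\ell,1_B^\ell,1_A^\ell,1_A^\ell)>0$, and some $(\ell x,\ell y,\ell z,\ell w)$ is the required solution. \hfill $\square$

\medskip

\textit{Proof of Theorem \ref{main}.} The semigroup $(\N,\times)$ acts on the compact space of $r$-colorings by $T_m\chi(n)=\chi(mn)$. Given a coloring $\chi$, choose $\chi'$ in a minimal closed invariant subset $Y$ of its orbit closure. Let $B$ be the color class of $1$ under $\chi'$.

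By minimality and compactness there is an $M$ such that every coloring in $Y$ gives the color $\chi'(1)$ to some $j\leq M$. Applying this to the colorings $T_n\chi'$ shows that $B$ is multiplicatively syndetic. Theorem \ref{refined}, with $A=B$, gives a solution in $B$. Some $T_m\chi$ agrees with $\chi'$ on its four entries, and multiplying the solution by $m$ makes it monochromatic for $\chi$. \hfill $\square$

\medskip

\textit{Proof of Theorem \ref{roth}.} At $v^0=(c_3+c_4,\,c_1+ic_2)$, the forms $x,y,z,w$ take the values $(c_3+c_4)c_i$. After multiplying the $c_i$ by this common factor, we may use Lemma \ref{local}(ii).

Let $n$ be suitable, with $n,\ell_n\geq c_4$, and apply Proposition \ref{formula} to $f_i=1_A^{\ell_n/c_i}$. By (\ref{dilate}) and (\ref{spread}), the inner integral has expectation at least $T-32\eps_n$, where
$$T=\int_{K^3}\phi(k_1)\phi(k_2)\phi(k_3)\,\phi\Bigl(\frac{c_1^2k_1+c_2^2k_2+c_3^2k_3}{c_4^2}\Bigr)\,dk.$$
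So it suffices to show that $T>0$. An invertible rational change of variables gives
$$T=\int\phi(k+c_2^2g)\,\phi(k-c_1^2g-c_3^2g')\,\phi(k+c_2^2g')\,\phi(k)\,dk\,dg\,dg'.$$

Let $W=\{\phi>0\}$. For each $L$, the set $\{(a,b)\in[L]^2:k+ag+bg'\in W\}$ has density at least $|W|/2$ for a set of triples $(k,g,g')$ of positive measure. If $L$ is large, the multidimensional Szemer\'edi theorem \cite{FK} shows that it then contains a homothetic copy of
$$\{(c_2^2,0),\ (-c_1^2,-c_3^2),\ (0,c_2^2),\ (0,0)\}.$$
One copy, with base point $(a,b)$ and ratio $\nu\geq1$ say, occurs with positive probability. The map $(k,g,g')\mapsto(k+ag+bg',\nu g,\nu g')$ preserves measure, so $T>0$. \hfill $\square$

\subsection{Proof of Proposition \ref{formula}}\label{postponed}

Put $s=w+z=|v_1|^2$ and $t=w-z=|v_2|^2$. Moving a Gaussian divisor from $v_1$ to $v_2$ leaves $x$ and $y$ unchanged and rescales $s$ and $t$. We average over many such moves and use the Cauchy--Schwarz inequality to eliminate $f_1$ and $f_2$. What is left is a correlation of $f_3$ and $f_4$ along four linear forms, weighted by $r(s)r(t)$. Lemma \ref{weights} removes the weight, and the correlation is then small unless $f_3$ and $f_4$ contain opposite quadratic phases.

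Recall that the \textit{height} of a positive rational number is the larger of its numerator and denominator in lowest terms.

\begin{definition}
Let $f,f'$ be limit functions bounded by $1$, and put
$$E(s,t)=f\Bigl(\frac{s+t}2\Bigr)f'\Bigl(\frac{s-t}2\Bigr).$$
The pair $(f,f')$ is \textit{mixing} if for every $\eps>0$ there is an $H$ with the following property. Whenever $a,b,a',b'\in\N$, $ab=a'b'$, and $a/a'$ has height greater than $H$, we have
\begin{align}\label{mix}
\lim\bigl|\E_{(s,t)\in R\cap\mathcal C}\,E(as,bt)\overline{E(a's,b't)}\bigr|\leq\eps
\end{align}
for every rectangle $R=[1,\sigma_1N]\times[1,\sigma_2N]$, every $Q\in\N$, and every coset $\mathcal C$ of $Q\Z^2$.
\end{definition}

The product in (\ref{mix}) involves the four pairwise independent forms
$$\psi_1,\psi_2=\frac{as\pm bt}2,\qquad\psi_3,\psi_4=\frac{a's\pm b't}2.$$

\begin{lemma}\label{katai}
If $(f,f')$ is mixing, then $\Lambda(f_1,f_2,f',f)=0$ for all limit functions $f_1,f_2$.
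\end{lemma}

\textit{Proof.} We may assume $|f_1|,|f_2|\leq1$. Then
$$\Lambda_N(f_1,f_2,f',f)=\frac1{N^2}\sum_vF(v_1v_2)E(|v_1|^2,|v_2|^2),$$
where $|F|\leq1$ and $F(0)=0$. Fix $\eps>0$, take $H\geq1/\eps$ as in the definition, and let $Y$ be large. Let $\mathcal P$ be the set of primes $p\equiv1\pmod4$ in $(H,Y]$, and let $P$ be their product. Factor each $p\in\mathcal P$ as $\varpi_p\bar\varpi_p$. The Gaussian integers with norm prime to $P$ have density
$$\varrho=\prod_{p\in\mathcal P}(1-1/p)^2.$$

The $v$ for which $p^2$ divides $|v_1v_2|^2$ for some $p\in\mathcal P$ have density $O(1/H)$, so they contribute $O(\eps)$ to $\Lambda$. Let $\mathcal M$ be the set of products having at most one of the factors $\varpi_p,\bar\varpi_p$ for each $p\in\mathcal P$, and let $\nu(m)$ be the number of factors of $m\in\mathcal M$. Each remaining $v$ has a unique expression
$$v_1=\delta u_1,\qquad v_2=(m/\delta)u_2,$$
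where $m\in\mathcal M$, $\delta$ is one of the $2^{\nu(m)}$ subproducts of $m$, and $|u_1u_2|^2$ is prime to $P$. Note that $v_1v_2=mu_1u_2$ does not depend on $\delta$.

Fix $m$ and an integer $j$ with $0\leq j\leq\log|m|^2$. Let $\mathcal D$ be the set of subproducts $\delta$ with $e^j\leq|\delta|^2<e^{j+1}$, and put $a_\delta=|\delta|^2$ and $b_\delta=|m/\delta|^2$. The contribution of $\mathcal D$ to $N^2\Lambda_N$ is
\begin{align}\label{block}
\sum_{u_1,u_2}F(mu_1u_2)\sum_{\delta\in\mathcal D}E(a_\delta|u_1|^2,b_\delta|u_2|^2).
\end{align}
Only those $u$ contribute for which $(|u_1|^2,|u_2|^2)$ lies in
$$R=[1,2Ne^{-j}]\times[1,2Ne^{j+1}|m|^{-2}].$$
Their number $Z$ is asymptotic to $4e\pi^2\varrho^2N^2|m|^{-2}$. By the Cauchy--Schwarz inequality, the squared modulus of (\ref{block}) is at most
$$Z\sum_{\delta,\delta'\in\mathcal D}\ \sum_{\substack{(s,t)\in R\\ \gcd(st,P)=1}}r(s)r(t)E(a_\delta s,b_\delta t)\overline{E(a_{\delta'}s,b_{\delta'}t)}.$$

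If $\delta=\delta'$, the inner sum is at most $Z$. If $\delta\neq\delta'$, then $a_\delta$ and $a_{\delta'}$ are distinct products of primes exceeding $H$, so their ratio has height greater than $H$. Lemma \ref{weights} lets us replace $r(s)r(t)$ by $r_Q(s)r_Q(t)$, with $P\mid Q$, at a cost of at most $\eps Z$. The new weight, together with the coprimality condition, is nonnegative, is constant on cosets of $Q\Z^2$, and has mean $\pi^2\varrho^2$. By (\ref{mix}), the inner sum therefore has modulus at most $(2\eps+o(1))Z$.

It follows that (\ref{block}), divided by $N^2$, has limit
$$O\Bigl(\varrho^2|m|^{-2}\bigl(|\mathcal D|^{1/2}+\eps^{1/2}|\mathcal D|\bigr)\Bigr).$$
The sets $\mathcal D$ partition the subproducts of $m$ into at most $1+\log|m|^2$ classes. Summing over $j$ and $m$, we obtain
\begin{align}\label{total}
|\Lambda|\ll\eps+\eps^{1/2}\varrho^2\sum_{m\in\mathcal M}\frac{2^{\nu(m)}}{|m|^2}+\varrho^2\sum_{m\in\mathcal M}\frac{2^{\nu(m)/2}}{|m|^2}\bigl(1+\log|m|^2\bigr)^{1/2},
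\end{align}
with an absolute implied constant.

The middle term is $\eps^{1/2}\prod_{p\in\mathcal P}(1-1/p)^4(1+4/p)\leq\eps^{1/2}$. In the last term, the weights $2^{\nu(m)/2}|m|^{-2}$ have sum $\prod_{p\in\mathcal P}(1+2\sqrt2/p)$. The mean of $\log|m|^2$ with respect to these weights is at most $\sum_{p\leq Y}2\sqrt2\,(\log p)/p\ll\log Y$. We also have $\sum_{p\in\mathcal P}1/p=\frac12\log\log Y+O_H(1)$. So by Jensen's inequality the last term of (\ref{total}) is
$$\ll_H(\log Y)^{-2}(\log Y)^{\sqrt2}(\log Y)^{1/2}.$$
This tends to $0$ as $Y\to\infty$, because $\sqrt2<3/2$. Thus $|\Lambda|\ll\eps+\eps^{1/2}$, and $\eps$ was arbitrary. \hfill $\square$

\begin{lemma}\label{pairs}
Let $f,f'$ be limit functions bounded by $1$. The pair $(f,f')$ is mixing in each of the following cases.
\begin{enumerate}
\item[(i)] One of $f,f'$ is orthogonal to $\mathcal Z$.
\item[(ii)] Both are elementary, and they are not two functions of type \textup{I} whose frequencies sum to $0$.
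\end{enumerate}
\end{lemma}

\textit{Proof.} It suffices to verify (\ref{mix}) when $Q$ is a multiple of any given integer. For even $Q$, each $\psi_i$ is integral on all of $\mathcal C$ or on none of it, and we may assume the former.

(i) Four pairwise independent forms have complexity at most $2$. By (N1) and the generalized von Neumann theorem (\cite{GT2}, Proposition 7.1), the limit in (\ref{mix}) is $0$.

(ii) Write $f=u\phi$ and $f'=u'\phi'$, where $u,u'$ are cutoffs whose moduli divide $Q$. For an integer $L\geq1$ to be chosen, partition $R\cap\mathcal C$ into $O(N)$ progressions with step $(2Q,2QL)$. Along these, the forms $\psi_i$ have steps
$$(d_1,d_2,d_3,d_4)=Q\,(a+Lb,\ a-Lb,\ a'+Lb',\ a'-Lb').$$
On each progression the product of the four cutoffs is the indicator of a segment. Segments of length less than $\gamma N$ contain $O(\gamma N^2)$ points in all, and we may let $\gamma\to0$ at the end. So it suffices to prove that
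\begin{align}\label{line}
\lim\bigl|\E_{n\in I}\,\phi(n_1+d_1n)\phi'(n_2+d_2n)\overline{\phi(n_3+d_3n)\phi'(n_4+d_4n)}\bigr|\leq\eps
\end{align}
whenever $|I|\gg N$.

Suppose first that one of $f,f'$ has type III. Apply Lemma \ref{nil} to $\phi,\phi',\bar\phi,\bar\phi'$. The resulting finite set $\Xi$ does not depend on $a,b,a',b'$, or $Q$. For $\theta\in\Xi$,
$$\frac1Q\sum_id_i\theta_i=\bigl[a(\theta_1+\theta_2)+a'(\theta_3+\theta_4)\bigr]+L\bigl[b(\theta_1-\theta_2)+b'(\theta_3-\theta_4)\bigr].$$
At least one of the four vectors $\theta_1\pm\theta_2$, $\theta_3\pm\theta_4$ in $\mathcal V$ is nonzero. Since $b/b'=a'/a$, there is at most one value of $a/a'$ for which both brackets vanish. Choose $H$ larger than the heights of these finitely many values. When $a/a'$ has height greater than $H$, each $\theta\in\Xi$ excludes at most one $L$. Any other $L$ gives (\ref{line}).

Now suppose $\phi=e(\alpha n^2+\beta n)$ and $\phi'=e(\alpha'n^2+\beta'n)$, with $\alpha,\alpha'\in\Theta$. We take $H=1$. Since $\psi_1^2-\psi_2^2=abst=\psi_3^2-\psi_4^2$, the phase in (\ref{line}) is
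$$(\alpha+\alpha')(\psi_1^2-\psi_3^2)+\beta(\psi_1-\psi_3)+\beta'(\psi_2-\psi_4).$$
If $\alpha+\alpha'\neq0$, choose $L$ with $d_1\neq d_3$. The leading coefficient $(d_1^2-d_3^2)(\alpha+\alpha')$ then lies outside $\M_2$, and by (W) the limit is $0$. If $\alpha+\alpha'=0$, then one of $\beta,\beta'$ lies outside $\M_1$, and the phase is linear with slope
$$Q\bigl[(a-a')(\beta+\beta')+L(b-b')(\beta-\beta')\bigr].$$
This lies outside $\M_1$ for all but at most one $L$, and (W) applies again. \hfill $\square$

\medskip

\textit{Proof of Proposition \ref{formula}.} We first show that $\Lambda(f_1,f_2,f_3,f_4)=0$ if $f_3$ or $f_4$ is orthogonal to $\mathcal K$. By Lemmas \ref{katai} and \ref{pairs}(i), we may replace both $f_3$ and $f_4$ by their projections on $\mathcal Z$, which are bounded. By Lemma \ref{span}, the one orthogonal to $\mathcal K$ can be approximated in $L^2$ by a finite combination of functions of types II and III. With this combination fixed, approximate the other by a finite combination of elementary functions. The errors are controlled by (\ref{L2}). For the approximants $\Lambda$ vanishes, by Lemmas \ref{katai} and \ref{pairs}(ii).

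By the cyclic symmetry in Lemma \ref{basic}, the same is true if $f_1$ or $f_2$ is orthogonal to $\mathcal K$. We may therefore replace every $f_i$ by its projection on $\mathcal K$. This does not change $\Phi_i$.

Next suppose $f_i=u_i(n)e(\alpha_in^2)$, where the $u_i$ are cutoffs and $\alpha_i\in\Theta_0$. By Lemmas \ref{katai} and \ref{pairs}(ii) and the cyclic symmetry, $\Lambda=0$ unless
$$\alpha_1=\alpha_2=\alpha_3=-\alpha_4.$$
The same holds for (\ref{limit}), by orthogonality of characters of $K$. When these equalities hold, the phases cancel, because $x^2+y^2+z^2=w^2$. The points $(v/\sqrt N,v)$ for $v\in\Z[i]^2$, each given mass $N^{-2}$, equidistribute in $\mathbb X$. So $\Lambda$ and (\ref{limit}) both equal
$$\int_{\mathbb X}u_1(x)u_2(y)u_3(z)u_4(w)\,dv.$$

Take all $\alpha_i=0$ in this identity and compare with (\ref{L2}). We see that each of $x,y,z,w$ maps the measure on $\{v:x,y,z,w\in\Omega\}$ to a measure with a density in $L^2(\Omega)$. Hence (\ref{limit}) is also $O(\|\Phi_j\|_2\prod_{i\neq j}\|\Phi_i\|_\infty)$ for each $j$. Finally, approximate $f_1,\dots,f_4$ in turn by finite combinations of functions of type I with frequencies in $\Theta_0$. Since $f\mapsto\Phi_f$ is an isometry on their closed span, the formula passes to the limit. \hfill $\square$

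\section{Examples}\label{examples}

The hypothesis on $B$ in Theorem \ref{refined} cannot be weakened to positive density. The odd numbers contain no solution of $x^2+y^2+z^2=w^2$, as one sees modulo $4$.

Congruences are not the only obstruction, so the group $K$ cannot be omitted from Proposition \ref{formula}. Let $\theta$ be irrational, and let
$$A=\{n\in\N:n^2\theta\in(1/8,3/8)\pmod1\}.$$
By Weyl's theorem, $A$ has relative density $1/4$ in every infinite arithmetic progression. A sum of three points of $(1/8,3/8)$ lies in $(3/8,9/8)$, and these arcs are disjoint in $\T$. So $A$ contains no solution either.

\section{Questions about quadratic equations and colorings}\label{questions}

Lemma \ref{katai} uses the factorization of $w^2-z^2$, and the cyclic symmetry then lets us pair each of the other variables with $w$. A general diagonal form has no such pairing.

\begin{question}
Let $a_1,\dots,a_4$ be nonzero integers, some nonempty subset of which sums to $0$. If $\sum_ia_ix_i^2=0$ has a solution in distinct positive integers, is it partition regular? When $\sum_ia_i=0$, does it have such a solution in every set of positive upper density?
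\end{question}

The equation $x^2+y^2+z^2=3w^2$ is a natural first case. In another direction, our use of limits gives no bounds.

\begin{question}
How large must $N$ be, in terms of $r$, for every $r$-coloring of $[N]$ to contain a monochromatic solution of $x^2+y^2+z^2=w^2$?
\end{question}

\begin{remark}
Our method does not decide the question of Erd\H{o}s and Graham. For Pythagorean triples, $s$ and $t$ are perfect squares up to a common factor. The corresponding weight is far sparser than $r(s)r(t)$, and we have no analogue of Lemma \ref{weights} for it.
\end{remark}

\end{document}
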